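\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cP{\mathcal{P}}
\def\ep{\varepsilon}
\def\k{\kappa}
\def\l{\lambda}
\def\L{\Lambda}
\def\SL{{\rm SL}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\covol}{covol}
\newtheorem*{mink}{Minkowski's Linear Forms Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\title{On improving Minkowski's theorem on linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Davenport and Schmidt showed that Dirichlet's theorem can be improved for an irrational exactly when it is badly approximable. We prove a counterpart for Minkowski's theorem on $n$ linear forms, for all large $n$. The lattices for which an improvement is possible form a set of Hausdorff dimension $n^2-4n+7$. Outside a set of smaller dimension they are those that split off a badly approximable plane. We also show that the lattices whose orbit under the full diagonal group is not dense form a set of dimension exactly $(n-1)^2$. The proofs combine measure rigidity with a new way of controlling escape of mass in higher rank.
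\end{abstract}
\maketitle

\section{Introduction}

In 1896 Minkowski published the following extension of Dirichlet's approximation theorem. A box will mean a set $\prod_p(-c_p,c_p)\subset\R^n$. It is \emph{admissible} for a lattice if it contains no nonzero lattice point.

\begin{mink}
A box that is admissible for a lattice $x\subset\R^n$ satisfies $c_1\cdots c_n\le\covol x$.
\end{mink}

Mordell \cite{Mor} asked how nearly this is sharp for a given lattice. The \emph{Mordell constant} $\k(x)$ is the supremum of $c_1\cdots c_n/\covol x$ over admissible boxes. Minkowski's theorem \emph{can be improved} for $x$ if $\k(x)<1$.

Call a plane lattice \emph{badly approximable} if $|v_1v_2|$ is bounded away from zero on its nonzero vectors. The two-sided form of the theorem of Davenport and Schmidt \cite{DS} is as follows (see also \cite{Sz}).

\begin{theorem*}
Minkowski's theorem can be improved for a plane lattice if and only if the lattice is badly approximable.
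\end{theorem*}

By the theorems of Khintchine and Jarn\'ik these lattices form a null set of full Hausdorff dimension. Andersen and Duke \cite{AD} extended the results of Davenport and Schmidt to other norms in the plane, and observed that Mordell's problem can be posed for such norms too.

Let $X_n=\SL(n,\R)/\SL(n,\Z)$ be the space of lattices of covolume one, a manifold of dimension $n^2-1$. Shapira and Weiss \cite{SW}, answering a question of Gruber and improving on \cite{GR}, showed that $\k=1$ almost everywhere on $X_n$. They raised the problem of characterizing the lattices with $\k<1$ and gave families of examples coming from number fields. Our aim is to solve this problem, for large $n$, up to a set of smaller dimension.

\section{Improving Minkowski's theorem in high dimensions}

Dimension will always mean Hausdorff dimension, and $n_0$ denotes a sufficiently large absolute constant. For $S\subset\{1,\dots,n\}$ let $\R^S$ be the corresponding coordinate subspace.

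\begin{definition}
A lattice $x$ \emph{splits along} $S$ if both $\R^S$ and its orthogonal complement are spanned by vectors of $x$.
\end{definition}

\begin{theorem}\label{t1}
Let $n\ge n_0$. The set of $x\in X_n$ for which Minkowski's theorem can be improved has dimension
\[
n^2-4n+7.
\]
Outside a set of dimension at most $n^2-\frac92n$, we have $\k(x)<1$ if and only if $x$ splits along a set $S$ with $|S|=2$ for which $x\cap\R^S$ is badly approximable.
\end{theorem}

The function $\k$ is lower semicontinuous, and it is invariant under the group $A$ of positive diagonal matrices of determinant one. So $\k(x)=1$ whenever $Ax$ is dense. Our second result determines the size of the set of all non-dense orbits.

\begin{theorem}\label{t2}
Let $n\ge n_0$. The set of $x\in X_n$ for which $Ax$ is not dense has dimension $(n-1)^2$. Outside a set of dimension at most $n^2-\frac52n$, the orbit $Ax$ fails to be dense if and only if $x$ splits along a set with one element.
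\end{theorem}

For a norm $F$ on $\R^n$ whose unit ball has critical determinant $\Delta_F$, put
\[
\k_F(x)=\Delta_F\,\sup_{a\in A}\ \min_{0\ne v\in ax}F(v)^n\le1 .
\]
For the sup-norm this is $\k(x)$. The other $p$-norms behave differently.

\begin{theorem}\label{t3}
Let $n\ge n_0$. For every norm $F$ the set of $x\in X_n$ with $\k_F(x)<1$ has dimension at most $(n-1)^2$. Equality holds for the $p$-norm when $1\le p<\infty$.
\end{theorem}

All three will be deduced from the following statement.

\begin{theorem}\label{t4}
Let $n\ge n_0$. Suppose that either
\begin{enumerate}[label=(\roman*)]
\item $r=1$ and $E$ is a proper closed $A$-invariant subset of $X_n$, or
\item $r=2$ and $E=\{x\in X_n;\ \k(x)\le c\}$ for some $c<1$.
\end{enumerate}
Then the lattices in $E$ that split along no set with $r$ elements form a set of dimension at most $n^2-(2r+\frac12)n$.
\end{theorem}

\subsubsection*{Remarks:}
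Margulis \cite{Mar} conjectured that orbit closures of higher rank diagonal actions are algebraic apart from rank one obstructions. Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the \emph{bounded} $A$-orbits form a set of dimension $n-1$ when $n\ge3$. Unbounded orbits can be irregular, as Shapira \cite{Sh} showed, and their averages can lose all their mass. Theorem \ref{t2} says that the algebraic obstruction is still the dominant one. We know of no earlier determination of either dimension for any $n\ge3$.

Escape of mass for a single flow was bounded by Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and their bound was shown to be sharp in \cite{DFSU}. The closest earlier work in higher rank is that of Kim \cite{Kim}, who studied divergence on average within a closed horosphere.

As in \cite{KKLM,DFSU}, we use the fact that a short rational subspace freezes certain digits of a lattice. Our entropy inequality is a local entropy average in the spirit of \cite{HS}, and Lemma \ref{stray} belongs to the parametric geometry of numbers of \cite{SS}. The new step is to move a tenth of the diagonal coordinates at random. This leaves a large group of digits unchanged but produces many different short subspaces, each of which freezes different digits in that group.

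\medskip
The next section collects the facts we need about lattices. In \S\ref{sparse} we state the main estimate, Theorem \ref{t5}, and deduce Theorem \ref{t4} from it. The estimate is proved in \S\S\ref{entropy}--\ref{short}, and Theorems \ref{t1}--\ref{t3} in \S\ref{final}. The logical order is
\[
\ref{t5}\rightarrow\ref{t4}\rightarrow\ref{t2}\rightarrow\ref{t1}\rightarrow\ref{t3}.
\]

\section{Geometry of numbers}

We write $|v|$ for the Euclidean norm and $x^*$ for the dual lattice. For $t\in\R^n$ with mean $\bar t$ put $a_t=\diag(e^{t_p-\bar t})$. The letter $C$ denotes constants that may depend on $n$ and on other fixed data. Constants implied by $\ll$ are absolute.

A subspace is \emph{rational} for a lattice $x$ if it is spanned by vectors of $x$. Take the lower convex hull of the points $(\dim V,\log\covol(x\cap V))$, with $V$ rational. This is the polygon of Stuhler and Grayson \cite{Gra}. Let $s_1\le\dots\le s_n$ be its slopes and $g_k=s_{k+1}-s_k$ its \emph{gaps}.

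If $g_k>0$, a unique rational subspace $V_k$ gives the vertex over $k$, and these subspaces are nested. We put $g_0=g_n=\infty$. For the dual lattice $g_{n-k}(x^*)=g_k(x)$ and $V_{n-k}(x^*)=V_k(x)^\perp$. A subset of $X_n$ is bounded if and only if $g_1,\dots,g_{n-1}$ are bounded on it.

Let $\pi_p(V)$ be the squared length of the projection of the $p$th unit vector to $V$, so that $\sum_p\pi_p(V)=\dim V$. The following standard facts are proved in the appendix.

\begin{lemma}\label{slopes}
Suppose that $g_k>0$.
\begin{enumerate}[label=(\roman*)]
\item Every $v\in x$ with $|v|<e^{s_{k+1}}$ lies in $V_k$. The space $V_k$ is spanned by vectors of $x$ of length at most $Ce^{s_k}$.
\item If $\|w^{\pm1}\|\le e^\eta$, the gaps of $wx$ and $x$ differ by at most $4n\eta$. If $g_k>4n\eta$ then $V_k(wx)=wV_k(x)$.
\item Multiply the $p$th coordinate by $e^u$. At $u=0$ the derivative of $s_1+\dots+s_k$ is $\pi_p(V_k)$. For any lattice, every $s_i$ is a nondecreasing Lipschitz function of $u$.
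\end{enumerate}
\end{lemma}

If $\R^S$ is rational for $x$ and $x'$ is the projection of $x$ to the complement, then a product of admissible boxes for $x\cap\R^S$ and $x'$ is admissible for $x$. Hence
\begin{equation}\label{tri}
\k(x)\ge\k(x\cap\R^S)\,\k(x').
\end{equation}

We need one deep result, namely \cite[Theorem 1.3]{EKL} together with the description of the algebraic measures in \cite{LW}.

\begin{theorem*}
Let $m\ge3$ and let $\nu$ be an $A$-invariant ergodic probability measure on $X_m$ with positive entropy for some element of $A$. Then $\nu$ is the invariant measure on a closed orbit of a block diagonal group whose blocks, after a permutation, all have the same size $d$.
\end{theorem*}

Let $b$ multiply $j$ of the coordinates by $e$, with the determinant then normalized. If the blocks contain $j_1,j_2,\dots$ of these coordinates, the entropy of $b$ is $\sum j_i(d-j_i)\le\frac dm\,j(m-j)$. Taking ergodic components, we find that
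\begin{equation}\label{ekl}
h_\nu(b)\le m^2/8
\end{equation}
for every $A$-invariant probability measure $\nu$ whose support is not all of $X_m$.

\section{Sparse vectors}\label{sparse}

Let $E$ and $r$ be as in Theorem \ref{t4}. Put $\ep=10^{-4}$ and let $T$ be a large integer.

\begin{definition}
A vector $w$ is \emph{$T$-sparse} if $|w|\le e^{3T}$ and $|w_p|\le e^{-T/8}$ for all but at most $3\ep n$ indices $p$. A lattice $x$ \emph{covers} $t\in\R^n$ if there is a subspace $V$ of dimension at least $r$, spanned by $T$-sparse vectors $w\in x$ with $|a_tw|\le e^{\ep T}$, such that $\covol a_t(x\cap V)\le1$.
\end{definition}

We choose $t$ at random as $t=\l y$. Here $\l$ is uniform on $[0,T]$, each $y_p$ has density $\cos^2(\pi u/2)$ on $[-1,1]$, and these variables are independent.

There is an absolute $\theta>0$ with the following property for all large $n$. For any set $B$ of at most $404$ indices and any $z\in[-\ep/2,\ep/2]^B$, the event
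\begin{equation}\label{window}
\l\ge T/2,\qquad |y_l-\bar y-z_l|\le\ep/10\quad(l\in B)
\end{equation}
has probability greater than $\theta$. Let $F_T$ be the set of $x\in E$ for which
\[
\Pr\bigl(\l\ge T/2,\ x\text{ does not cover }t,\ x^*\text{ does not cover }{-t}\bigr)\ge\theta .
\]

\begin{theorem}\label{t5}
Let $n\ge n_0$. Every point of $X_n$ has a neighborhood $U$ such that, for all large $T$, the set $F_T\cap U$ can be covered by $\delta^{-(n^2-5n)}$ balls of radius $\delta=e^{-5T}$.
\end{theorem}

We shall use repeatedly that if the $T$th set of a sequence is covered by $C\delta_T^{-s}$ balls of exponentially small radius $\delta_T$, then the points lying in infinitely many of the sets have dimension at most $s$.

Let $Y_T(x)$ be the span of the $T$-sparse vectors of $x$, and $W_T(x)$ the span of those of length at most $e^{3\ep T}$.

\begin{lemma}\label{count}
Outside a set of dimension at most $n^2-(2r+\frac12)n$, every $x\in X_n$ satisfies the following for all large $T$.
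\begin{enumerate}[label=(\roman*)]
\item $Y_T(x)$ and $Y_T(x^*)$ have dimension less than $200$.
\item $\dim(W_T(x)+W_{T+1}(x))+\dim(W_T(x^*)+W_{T+1}(x^*))\le2r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $x=g\Z^n$ with $g$ bounded. In each part we bound the measure of a $\delta$-neighborhood of the bad set, which bounds its covering number at scale $\delta$.

(i) Double the two bounds in the definition of sparseness. The resulting set of vectors has volume at most $Ce^{-nT/10}$. By the Siegel--Rogers formula for linearly independent tuples \cite{Rog}, the lattices with $200$ independent vectors in it have measure at most $Ce^{-20nT}=C\delta^{5n}$, where $\delta=e^{-4T}$. They include the $\delta$-neighborhood of the set where $\dim Y_T(x)\ge200$. The dual is treated in the same way.

(ii) Let $\delta=e^{-T/8-3\ep T}$. Within $\delta$ of a lattice violating (ii), there are $j_1$ independent vectors in $x$ and $j_2$ in $x^*$, with $j=j_1+j_2=2r+1\le5$. They have length at most $Ce^{3\ep T}$, and their coordinates are at most $Ce^{-T/8}$ outside a common set $B$ of $\lfloor15\ep n\rfloor$ indices.

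Write these vectors as $gw$ and ${}^tg^{-1}w'$ with $w,w'$ integral. There are at most $Ce^{15\ep nT}$ choices for $B$ and these integer vectors. Fix one, and let $W$ and $W'$ be the spans of the $w$ and the $w'$. The Gram determinants are at least one, so unit vectors of $W$ and $W'$ are combinations of them with coefficients at most $Ce^{12\ep T}$.

Put $\eta=Ce^{-T/8+12\ep T}$. Each row of $g$ with index outside $B$ lies within $\eta$ of $W^\perp$. Each unit vector of $W'$ lies within $\eta$ of the span of the rows with index in $B$. These two conditions involve disjoint sets of rows. They have measures at most $C\eta^{j_1(n-|B|)}$ and, by rotation invariance, $C\eta^{j_2(n-|B|)}$. Rescaling $g$ by a bounded factor changes only the constants, so the condition $\det g=1$ is harmless. The total measure is at most
\[
Ce^{15\ep nT}\eta^{j(1-15\ep)n}\le C\delta^{(j-1/2)n}.\qedhere
\]
\end{proof}

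\subsection*{Proof of Theorem \ref{t4}}
By Theorem \ref{t5} and Lemma \ref{count} it suffices to treat $x\in E$ such that, for all large $T$, we have $x\notin F_T$ and both parts of the lemma hold.

Take a largest Pl\"ucker coordinate of $Y_T(x)$ and one of $Y_T(x^*)$. This gives a set $B$ of at most $400$ indices such that
\begin{equation}\label{dom}
|w|\le C\max_{l\in B}|w_l|\qquad\text{for }w\in Y_T(x)\cup Y_T(x^*).
\end{equation}
We may add any four indices to $B$. Since $x\notin F_T$, for every $z$ there is a $t$ satisfying \eqref{window} such that $x$ covers $t$ or $x^*$ covers $-t$. By \eqref{dom} the vectors that span the covering subspace have length at most $Ce^{2\ep T}$. So this subspace lies in $W_T(x)$ or in $W_T(x^*)$, respectively.

First take every $z_l=\ep/2$. By \eqref{dom}, $a_t$ expands all of $Y_T(x)$ by an exponentially large factor, so $x$ does not cover $t$. Hence $\dim W_T(x^*)\ge r$, and by symmetry $\dim W_T(x)\ge r$. Lemma \ref{count}(ii) now shows that $W_T(x)=W$ and $W_T(x^*)=W'$ are independent of large $T$ and have dimension $r$.

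Let $S$ and $S'$ index nonzero Pl\"ucker coordinates of $W$ and $W'$, and suppose that $S\ne S'$. Add $S\cup S'$ to $B$. Let $z$ be $\ep/2$ at one index of $S\setminus S'$, $-\ep/2$ at one index of $S'\setminus S$, and zero elsewhere. Under \eqref{window} the covolumes of $a_t(x\cap W)$ and $a_{-t}(x^*\cap W')$ both tend to infinity with $T$. This is a contradiction, as $W$ and $W'$ are the only possible covering subspaces.

Therefore $W=W'=\R^S$. This subspace is rational for both $x$ and $x^*$, so $x$ splits along $S$.\qed

\section{An entropy inequality}\label{entropy}

We begin the proof of Theorem \ref{t5}. Let $U$ be small and suppose that the conclusion fails. Then for infinitely many $T$ the set $F_T\cap U$ has an $e^{-5T}$-separated subset with at least $e^{5T(n^2-5n)}$ elements. Let $x$ be uniform on this subset and independent of $(\l,y)$, and put
\[
\L=a_{\l y}x\in E .
\]
From now on $n$ is fixed and $o(1)$ refers to $T\to\infty$ along a subsequence.

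We may assume that each $g_k(\L)$ converges in law on $[0,\infty]$. Choose $\rho=\rho(T)\le\log T$ tending to infinity so slowly that
\begin{equation}\label{slow}
\lim_{G\to\infty}\ \limsup_{T\to\infty}\ \Pr\bigl(G\le g_k(\L)\le2\rho^3\bigr)=0\qquad(0<k<n).
\end{equation}

Call a lattice \emph{clean} if, whenever $g_k\ge\rho$, each $\pi_p(V_k)$ is within $\rho^{-2}$ of $0$ or $1$. Such a $V_k$ is within $C/\rho$ of a coordinate subspace $\R^{S_k}$. A pair $(i,j)$ is \emph{frozen} for a lattice if the lattice is clean and $j\in S_k$, $i\notin S_k$ for some $k$ with $g_k\ge\rho$.

\begin{lemma}\label{clean}
$\L$ is clean with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Fix $k$ and $p$ and vary only $t_p$. If $g_k\ge\rho$ at some point of an interval of length $\rho/(5n)$, then $V_k$ is transported by the flow throughout that interval. The ratio $\pi_p/(1-\pi_p)$ is then proportional to $e^{2t_p}$. So $\rho^{-2}<\pi_p<1-\rho^{-2}$ on a part of length at most $2\log\rho$. Given $\l\ge\sqrt T$, the variable $t_p\in[-\l,\l]$ has density at most $1/\l$, and the lemma follows.
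\end{proof}

Let $J$ and $J'$ be disjoint sets of indices. For a $J\times J'$ matrix $\Theta$ let $u(\Theta)$ be the identity matrix with $\Theta$ added in these positions. Such matrices form an abelian group. Since $U$ is small, its points are $u(\Theta)g'x_0$, with $g'$ in a fixed smooth transversal to this group.

Partition the transversal into cells of size $e^{-5T}$. Let $\cP_t$ be the partition of $U$ that records the cell of $g'$ and, for each $(i,j)\in J\times J'$, the binary digits of $\Theta_{ij}$ down to size $e^{-(t_i-t_j)_+}$. It depends only on the coordinates of $t$ in $J\cup J'$. If $\|t\|_\infty\le T$ and $x,x'$ lie in one atom, then
\begin{equation}\label{near}
a_tx'=u(\Delta)\bigl(1+O(e^{-3T})\bigr)a_tx,\qquad \Delta_{ij}=e^{t_i-t_j}(\Theta'_{ij}-\Theta_{ij}),\quad|\Delta_{ij}|\le C.
\end{equation}
Put $\sigma(y)=\sum_{J\times J'}(y_i-y_j)_+$, and let $H$ denote Shannon entropy with respect to the law of $x$.

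\begin{lemma}\label{lower}
For fixed $R>0$, uniformly in $y$, $J$ and $J'$,
\[
\E_\l\,H\bigl(\cP_{(\l+R)y}\mid\cP_{\l y}\bigr)\ge R\bigl(\sigma(y)-25n\bigr)-o(1).
\]
\end{lemma}

\begin{proof}
Recording all entries of $\Theta$ down to size $e^{-5T}$, together with the cell of $g'$, gives entropy at least $5T(n^2-5n)-C$. The partition $\cP_0$ accounts for at most $5T(n^2-|J||J'|)+C$ of this. The digits not recorded by $\cP_{Ty}$ account for at most $5T|J||J'|-T\sigma(y)+C$.

Hence the nondecreasing function $f(\l)=H(\cP_{\l y}\mid\cP_0)$ satisfies $f(T)\ge T(\sigma(y)-25n)-C$. The mean of $f(\l+R)-f(\l)$ is at least $\frac RT(f(T)-f(R))$, and $f(R)$ is bounded.
\end{proof}

\begin{lemma}\label{frozen}
Fix $J$, $J'$ and $K\ge1$. Let $y^1,\dots,y^K$ be obtained from $y$ by independently resampling the coordinates outside $J\cup J'$. Then
\[
\E\sum(y_i-y_j)_+\le25n+o(1),
\]
where the sum is over the pairs $(i,j)\in J\times J'$ that are frozen for at least one of the lattices $a_{\l y^1}x,\dots,a_{\l y^K}x$.
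\end{lemma}

\begin{proof}
Fix $\l,y,y^1,\dots,y^K$. For each of the $K$ lattices reveal whether it is clean, and if so the sets $S_k$ with $g_k\ge\rho$. This information has entropy at most $C$.

Let $x,x'$ lie in one atom of $\cP_{\l y}$ and give the same information. Suppose that $(i,j)$ is frozen at $t=\l y^\nu$ by $V_k$. We have $\cP_t=\cP_{\l y}$, so \eqref{near} applies, with a matrix $\Delta$ that does not depend on $\nu$. By Lemma \ref{slopes}(ii) the map in \eqref{near} takes $V_k(a_tx)$ to $V_k(a_tx')$. Both are within $C/\rho$ of $\R^{S_k}$. Since $j\in S_k$ and $i\notin S_k$, it follows that $|\Delta_{ij}|\le C/\rho$.

So, for fixed $R$ and large $T$, the new digits of $\Theta_{ij}$ in $\cP_{(\l+R)y}$ take at most two values. Any other entry contributes entropy at most $R(y_i-y_j)_+ +C$. Compare with Lemma \ref{lower}, divide by $R$, and let $R$ be large.
\end{proof}

The point of this lemma is that the bound does not depend on $K$. We shall apply it to a \emph{random labeling}: each index independently goes to $J$, to $J'$ or to neither, with probabilities $0.7$, $0.2$ and $0.1$. With $K=1$ this gives
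\begin{equation}\label{all}
\E\sum_{(i,j)\text{ frozen for }\L}(y_i-y_j)_+\ll n .
\end{equation}

Put $h=\lceil\sqrt n\,\rceil$. A \emph{middle gap} is a gap $g_k\ge\rho^2$ with $h\le k\le n-h$.

\begin{lemma}\label{middle}
For large $T$ the probability that $\L$ has a middle gap is $\ll n^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\chi$ be the convex function with $\chi(0)=0$ whose derivative is $2u/\rho^2$ truncated to $[-1,1]$. Put $\psi=\min_\mu\sum_i\chi(s_i-\mu)\ge0$. At a minimizing $\mu$ let $c_i=\chi'(s_i-\mu)$ and $w_k=c_{k+1}-c_k$. Then
\[
\sum c_i=0,\qquad0\le w_k\le2g_k/\rho^2,\qquad\sum w_k\le2 .
\]
The function $\psi(a_{\l y}x)$ is Lipschitz in $\l$. By partial summation and Lemma \ref{slopes}(iii), its derivative is almost everywhere
\[
\psi'=-\sum_kw_k\sum_p\pi_p(V_k)(y_p-\bar y).
\]
The terms with $g_k<\rho$ are $o(1)$. For the others, if $\L$ is clean, the inner sum is
\[
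\frac1n\sum_{j\in S_k,\ i\notin S_k}\bigl(|y_i-y_j|-2(y_i-y_j)_+\bigr)+o(1).
\]
Since $\psi$ is bounded at $\l=0$, we have $\E\,\psi'\ge-o(1)$.

Except with probability exponentially small in $n$, no interval of length $1/10$ contains $n/4$ of the $y_i$. In that case $\sum_{j\in S,i\notin S}|y_i-y_j|\gg|S|(n-|S|)$ for every $S$. Thus Lemma \ref{clean} and \eqref{all} give
\[
\E\sum_{i<j}(c_j-c_i)=\E\sum_kw_k\,k(n-k)\ll n .
\]
If $g_k\ge\rho^2$ then $c_k=-1$ or $c_{k+1}=1$. As $\sum c_i=0$, the sum on the left is then at least $n\min(k,n-k)$. The lemma follows from Markov's inequality.
\end{proof}

\section{The use of measure rigidity}

The gaps $g_k\ge\rho^3$ cut the list of slopes into blocks. If there is no middle gap, one block has length at least $n-2h$. Call a lattice \emph{tame} if it is clean, has no middle gap, and all its other blocks have length less than $r$. For $r=1$ this means that there is only one block.

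\begin{lemma}\label{tame}
Along a subsequence, the probability that $\L$ is tame is $\ll1/n$.
\end{lemma}

\begin{proof}
\emph{The long block.} Let $V_-\subset V_+$ be the subspaces that bound the long block. They are near $\R^{S_-}\subset\R^{S_+}$. Put $M=S_+\setminus S_-$. The vectors of $V_+$ that vanish on $S_-$ form a complement to $V_-$, and they project isomorphically to $\R^M$. This identifies $V_+/V_-$ with $\R^M$, almost isometrically. Let $\Pi(\L)\in X_{|M|}$ be the image of $\L\cap V_+$, rescaled to covolume one. The identification depends smoothly on $V_\pm$, and it commutes with $A$ and with $\SL(\R^M)$.

In this proof take $J=\{i;\ y_i>\frac1{20}\}$ and $J'=\{j;\ y_j<-\frac1{20}\}$. Discarding an event of exponentially small probability, we assume that both have at least $0.44n$ elements. Then at least $0.18n^2$ pairs of $J\times J'$ lie in $M\times M$.

Let the \emph{pattern} $\omega$ consist of $J$, $J'$ and the sets $S_k$ with $g_k\ge\rho^3$. Consider the law of $\Pi(\L)$ restricted to the event that $\L$ is tame with pattern $\omega$. By \eqref{slow} these finite measures are tight, so we may assume that they converge to measures $\nu_\omega$. Let $\tau$ be their total mass. We must show that $\tau\ll1/n$.

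A fixed translation of $t$ changes the law of $(\l,y)$ by $o(1)$ in total variation. By \eqref{slow} and Lemmas \ref{slopes}(ii) and \ref{clean}, it preserves tameness and the pattern outside an event of probability $o(1)$. Hence $\nu_\omega$ is invariant under the diagonal group.

\emph{The support of $\nu_\omega$ is proper.} For $r=1$ it lies in $E$. For $r=2$ let $\L_0$ be in the support, so that $\L_0$ is a limit of $\Pi(\L)$ for tame $\L\in E$ with pattern $\omega$. Multiply the coordinates belonging to each block by the reciprocal of the exponential of its mean slope. This is an element of $A$. The factors decrease from block to block, so the flag still tends to the coordinate flag, while the covolumes of its successive quotients now tend to one.

A subsequence therefore converges to a lattice of $E$ that has a rational coordinate flag with quotients $\Z,\dots,\Z,\L_0,\Z,\dots,\Z$. By \eqref{tri} we get $\k(\L_0)\le c<1$.

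So \eqref{ekl} applies to $\nu_\omega$, once normalized, and to the element $b$ that multiplies the coordinates in $J\cap M$ by $e$.

\emph{Counting digits.} Fix $\xi>0$. For each $\omega$ choose a finite partition of $X_{|M|}$ with $\nu_\omega$-null boundaries. One \emph{exceptional} atom has mass less than $\xi$. The others lie in a compact set and have diameter at most $\eta$. Here we first take $\eta_1$ much smaller than the injectivity radius of that compact set, and then $\eta$ much smaller than $\eta_1$.

Let $N$ be large and $R=10N$. The \emph{name} of a tame $\L$ is the list of atoms containing $b^s\Pi(\L)$ for $0\le s\le N$. By \eqref{ekl} and weak convergence, tameness, pattern and name together have entropy at most $N(\tau n^2/8+\xi)$, once $N$ and then $T$ are large. Conditioning on $\l$, $y$ and $\cP_{\l y}$ can only reduce this.

Fix $\l$, $y$, an atom of $\cP_{\l y}$, a pattern and a name. Measure $\Delta$ in \eqref{near} from a fixed point of the atom, and let $\Delta_M$ be its part in $M\times M$. Reveal the other entries of $\Delta$ to precision $\eta e^{-N}$. For two lattices that agree so far,
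\begin{equation}\label{piece}
\Pi(\L')=u(\Delta'_M-\Delta_M)\bigl(1+O(\eta e^{-N})\bigr)\Pi(\L).
\end{equation}
Now let $s$ run from $0$ to $N$. When $s=0$, or when the $s$th atom of the name is exceptional, reveal the position of $\Delta_M$ in a grid of mesh $\eta_1e^{-s}$.

We claim that after step $s$ the matrix $\Delta_M$ is known to within $\eta_1e^{-s}$. Only a non-exceptional step needs comment. Conjugating \eqref{piece} by $b^s$ multiplies $\Delta'_M-\Delta_M$ by $e^s$, and by induction the result is at most $e\eta_1$. This is below the injectivity radius, and the two lattices lie in one atom. So the result is in fact $O(\eta)$, which proves the claim.

Each exceptional step with $s\ge1$ thus has at most $4^{n^2}$ outcomes. By invariance, the expected number of such steps is at most $C\xi N$ for large $T$.

We have $R(y_i-y_j)\ge N$ on $J\times J'$. So, up to a bounded amount, the entries revealed outside $M\times M$ are digits recorded by $\cP_{(\l+R)y}$. Inside $M\times M$ we have saved $N$ on each of at least $0.18n^2$ entries. Bounding all remaining digits trivially gives
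\[
\E\,H\bigl(\cP_{(\l+R)y}\mid\cP_{\l y}\bigr)\le R\,\E\sigma-0.18\,\tau n^2N+\tfrac18\tau n^2N+C\xi N+C_\xi+o(1).
\]
Compare with Lemma \ref{lower}, and let $N\to\infty$ and then $\xi\to0$. We obtain $0.055\,\tau n^2\le250n$.
\end{proof}

\section{Short vectors are sparse}\label{short}

Call an index $p$ \emph{low} for a lattice if $\pi_p(V_k)\ge\frac14$ for some $k<h$ with $g_k\ge\rho^2$. For given $x$ and $\l$, let $\mu_p$ be the probability over $y$ that $\L$ is clean, $p$ is low for $\L$, and $|y_p|\le1-\ep$.

\begin{lemma}\label{low}
Fix $K\ge1$. If $n$ is large in terms of $K$, then for large $T$
\[
\E\sum_p\min(\mu_p,1/n)\ll1/K .
\]
\end{lemma}

\begin{proof}
Fix $x$, $\l$ and $p$. The set of $y\in\R^n$ for which $\L$ is clean and $p$ is low is invariant under adding multiples of $(1,\dots,1)$. Choose a subset $\mathcal G$ with the same invariance such that
\[
\Pr(y\in\mathcal G,\ |y_p|\le1-\ep)=\min(\mu_p,1/n).
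\]
Let $q(u)$ be the probability of $\mathcal G$ given $y_p=u$. Changing $u$ amounts to translating all the other coordinates. Their density has Fisher information $\pi^2$, so the Cauchy--Schwarz inequality shows that $q$ is Lipschitz with constant $\pi\sqrt n$. The density of $y_p$ is $\gg1$ on $[-1+\ep,1-\ep]$, so the integral of $q$ there is $\ll1/n$. It follows that
\begin{equation}\label{qsmall}
q(u)\ll n^{-1/4}\qquad(|u|\le1-\ep).
\end{equation}

Fix such a value $y_p=u$ with $q=q(u)>0$. Take a random labeling conditioned on $p\in J'$. Let $\gamma$ be the probability of $\mathcal G$ given the labeling and the coordinates of $y$ in $J\cup J'$.

The law of the other coordinates conditioned on $\mathcal G$ has relative entropy $\log(1/q)$ with respect to the product measure. Its marginal on $J\cup J'$ has density $\gamma/q$. Each coordinate is kept with probability $0.9$. Shearer's inequality for relative entropy (see \cite{MT}) says that the marginal then has, on average, at most $0.9$ times the full relative entropy. That is,
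\[
\E\bigl(\log(1/\gamma)\mid\mathcal G\bigr)\ge0.1\log(1/q).
\]
On the other hand
\[
\log(1/\gamma)\le\log K+\mathbf 1_{\gamma<1/K}\log(1/q)+\log_+(q/\gamma),
\]
and the last term has conditional mean $\E\bigl((\gamma/q)\log_+(q/\gamma)\bigr)\le1$. By \eqref{qsmall}, for large $n$ we get $\Pr(\gamma<1/K\mid\mathcal G)\ge1/20$.

Now resample $K$ times as in Lemma \ref{frozen}. Some $y^\nu$ lies in $\mathcal G$ with probability
\[
\E\bigl(1-(1-\gamma)^K\bigr)\ge\tfrac K2\,\E(\gamma\,\mathbf 1_{\gamma<1/K})\ge Kq/40 .
\]
Integrate over $u$. With probability $\gg K\min(\mu_p,1/n)$ we have $p\in J'$, $y_p\le1-\ep$, and $p$ is low for a clean lattice $a_{\l y^\nu}x$. In that event $(i,p)$ is frozen for all but at most $h$ indices $i$.

Except with exponentially small probability, $J$ contains $\gg n$ indices with $y_i>1-\ep/2$. The pairs $(i,p)$ then contribute $\gg n$ to the sum in Lemma \ref{frozen}. Summing over $p$ and averaging over $x$ and $\l$ finishes the proof.
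\end{proof}

Call $p$ \emph{stray} if $y_p\ge-1+\ep$ and there is a vector $v\in\L$ with
\begin{equation}\label{str}
|v|\le e^{s_h-\rho^3/2}\qquad\text{and}\qquad|v_p|>e^{t_p-\l/2}|v| .
\end{equation}

\begin{lemma}\label{stray}
Fix $K\ge1$. If $n$ is large in terms of $K$, then for large $T$ the expected number of stray indices is $\ll n/K$.
\end{lemma}

\begin{proof}
Let $k_-$ be the largest $k<h$, and $k_+$ the least $k\ge h$, with $g_k\ge\rho^2$. Call $p$ \emph{blocked} if $\pi_p(V_{k_+})\le\frac34$. At most $4(n-k_+)$ indices are blocked. By Lemma \ref{middle} their expected number is $\ll\sqrt n$.

Fix $x$, $\l\ge\sqrt T$ and all coordinates of $t$ but $t_p$. Start at a value of $t_p$ for which $p$ is stray, with $v$ as in \eqref{str}, and multiply the $p$th coordinate by $e^u$ for $u\ge0$. Up to scale, this increases $t_p$ by $u$.

Let $u_1\ge0$ be the first time at which $|v_p|\ge|v|/2$. By \eqref{str} we have $t_p+u_1\le\l/2$. For $u\ge u_1$ the inequality $|v_p|\ge|v|/2$ persists, and
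\begin{equation}\label{vlen}
|v(u)|\le2e^{u-u_1}|v(0)| .
\end{equation}

Suppose that $p$ is low or blocked during at most half of $[0,u_1]$. Truncate each $s_i$ to the interval $[s_h-n\rho^2,s_h+n\rho^2]$ and let $Q$ be the sum. By Lemma \ref{slopes}(iii) every term is nondecreasing in $u$. The terms with $k_-<i\le k_+$ are not truncated. So when $p$ is neither low nor blocked,
\[
Q'\ge\pi_p(V_{k_+})-\pi_p(V_{k_-})\ge\tfrac12 .
\]
Since $|Q-ns_h|\le n^2\rho^2$, we get
\[
s_h(u_1)\ge s_h(0)+\frac{u_1}{4n}-2n\rho^2 .
\]
Together with \eqref{str} and \eqref{vlen}, this shows that for large $T$
\[
s_1(u)\le\log|v(u)|<s_h(u)-n\rho^2\qquad\text{when }u_1\le u\le u_1+\frac{u_1}{4n}+1 .
\]
At such a time some $k<h$ has $g_k\ge\rho^2$ and $s_{k+1}>\log|v|$. Then $v\in V_k$ by Lemma \ref{slopes}(i), so $p$ is low.

Thus every stray value of $t_p$ is the left endpoint of an interval of one of two kinds. Either $p$ is low or blocked on more than half of it, or $p$ is low on a proportion at least $1/(5n)$ of it. All these intervals lie in the range $|t_p|\le(1-\ep)\l$, where the density of $t_p$ is comparable to $1/\l$. By the Vitali covering lemma, for given $x$ and $\l$,
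\[
\Pr(p\text{ stray})\ll n\mu_p+n\,\Pr(\L\text{ not clean})+\Pr(p\text{ blocked}).
\]
The left side is at most one, so we may replace $\mu_p$ by $\min(\mu_p,1/n)$. Sum over $p$ and apply Lemmas \ref{clean} and \ref{low}.
\end{proof}

\subsection*{Proof of Theorem \ref{t5}}
The proof of Lemma \ref{stray} used only the size and separation of the set from which $x$ is drawn. Duality is locally bi-Lipschitz and $y$ is symmetric, so the lemma applies equally to $\L^*=a_{-t}x^*$.

Choose $K$ large in terms of $\theta$, and then $n_0$ large. Neither choice depends on $E$ or $U$. By Lemmas \ref{clean}, \ref{middle}, \ref{tame} and \ref{stray} and the law of large numbers, for some arbitrarily large $T$ the following hold with probability greater than $1-\theta$.
\begin{enumerate}[label=(\roman*)]
\item $\L$ is clean and has no middle gap, but is not tame.
\item Each of $\L$ and $\L^*$ has at most $\ep n$ stray indices.
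\item $|\bar y|\le\ep$, and $|y_p|>1-\ep$ for at most $2\ep n$ indices $p$.
\end{enumerate}
Suppose that they hold and that $\l\ge T/2$. By (i), after passing to the dual if necessary, there is a $k$ with $r\le k<h$ and $g_k\ge\rho^3$. Since $s_1\ge-2T-C$ and the slopes sum to zero,
\[
s_k\le\frac{k(2T+C)}{n-k}\le\frac{\ep T}2 .
\]
By Lemma \ref{slopes}(i), $V_k$ is spanned by vectors $v\in\L$ with $|v|\le e^{\ep T}$ that satisfy the first inequality in \eqref{str}.

Let $w=a_t^{-1}v\in x$, so that $|w|\le e^{3T}$. If $p$ is not stray and $y_p\ge-1+\ep$, then
\[
|w_p|=e^{\bar t-t_p}|v_p|\le e^{\bar t-\l/2}|v|\le e^{-T/8}.
\]
Hence $w$ is $T$-sparse. Also $\covol(\L\cap V_k)\le1$, so $x$ covers $t$.

Thus the event in the definition of $F_T$ has probability less than $\theta$ on average over $x$. This is impossible, since $x$ is drawn from $F_T$.\qed

\section{The dimension formulas}\label{final}

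The lattices that split along a set with $r$ elements lie on countably many orbits of block diagonal groups. They form a set of dimension $r^2+(n-r)^2-1$. This is $(n-1)^2$ for $r=1$ and $n^2-4n+7$ for $r=2$.

Suppose that $x$ splits along $S$ and that $a_jx\to x_\infty$ with $a_j\in A$. The covolumes of the intersections of $a_jx$ with $\R^S$ and with its complement are bounded below and have constant product. So along a subsequence
\begin{equation}\label{limit}
a_j(x\cap\R^S)\ \text{ converges to a lattice of }\R^S\text{ contained in }x_\infty .
\end{equation}

\subsection*{Proof of Theorem \ref{t2}}
If $x$ splits along one index, then by \eqref{limit} every lattice in $\overline{Ax}$ has a nonzero vector on a coordinate axis. So $Ax$ is not dense.

Conversely, a non-dense orbit misses some member of a fixed countable base of open sets. The lattices whose orbits miss a given member form a proper closed invariant set. Apply Theorem \ref{t4}(i) to each of these sets.\qed

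\subsection*{Proof of Theorem \ref{t1}}
Let $x$ split along $S$, with $|S|=2$ and $x\cap\R^S$ badly approximable. If $\k(x)=1$, Mahler's compactness criterion gives a limit $x_\infty$ of the orbit for which $(-1,1)^n$ is admissible. By Haj\'os's theorem \cite{Haj}, $x_\infty$ has a full flag of rational coordinate subspaces. One of these meets $\R^S$ in a coordinate axis. So the limit in \eqref{limit} has a nonzero vector on that axis. But this limit is badly approximable. Hence $\k(x)<1$.

Badly approximable plane lattices have full dimension. Their direct sums with arbitrary lattices of $\R^{n-2}$ therefore give a subset of $X_n$ of dimension $n^2-4n+7$ on which $\k<1$.

Conversely, apply Theorem \ref{t4}(ii) with $c=1-1/j$ for all $j\ge2$. Outside a set of dimension at most $n^2-\frac92n$, every $x$ with $\k(x)<1$ splits along some $S$ with $|S|=2$. This proves the dimension formula.

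If $x\cap\R^S$ is not badly approximable, its Mordell constant is one. By \eqref{tri} the projection $x'$ then has $\k(x')<1$, so its orbit in $X_{n-2}$ is not dense. After increasing $n_0$ by two, Theorem \ref{t2} shows that such $x$ form a set of dimension at most $(n-3)^2+4<n^2-\frac92n$.\qed

\subsection*{Proof of Theorem \ref{t3}}
A dense orbit accumulates on a critical lattice, so the upper bound follows from Theorem \ref{t2}.

Let $F$ be a $p$-norm with $p<\infty$, and consider the lattices $x'\oplus\Z\beta e_n$ with $x'\subset\R^{n-1}$. They form a closed $A$-invariant set of dimension $(n-1)^2$. By Mahler's criterion it suffices to show that none of them is critical.

In such a lattice every vector outside $x'$, other than $\pm\beta e_n$, has norm greater than $\beta$. Replace $\beta e_n$ by $(\beta-\eta')e_n+\eta e_1$, with $\eta>0$ small and $\eta'>0$ much smaller. This lowers the covolume without lowering the minimum of $F$. So the lattice is not critical.\qed

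\section{Concluding remarks}

We have not computed $n_0$, and the method says nothing for small $n$, since Lemma \ref{low} needs many coordinates. For $n=2$ the expression $n^2-4n+7$ gives the correct value $3$. It is natural to expect that both dimension formulas hold for every $n\ge3$.

The bounds for the exceptional sets are probably far from the truth. Lemma \ref{count}(ii) measures only the cost of passing from one approximate splitting to another. It does not use the parts of the orbit that run along these splittings.

\appendix
\section{Lemmas about slopes}

\begin{proof}[Proof of Lemma \ref{slopes}]
Put $P(k)=s_1+\dots+s_k$.

(i) If $v\notin V_k$ then $e^{P(k+1)}\le\covol(x\cap(V_k+\R v))\le e^{P(k)}|v|$. For the second statement, the product of the first $k-1$ successive minima of $x\cap V_k$ is at least $e^{P(k-1)}$. By Minkowski's second theorem the product of all $k$ is at most $Ce^{P(k)}$.

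(ii) Applying $w$ changes every logarithmic covolume, and hence $P$, by at most $n\eta$. This bounds the change in the gaps. Let $V\ne V_k$ be rational of dimension $k$. Submodularity of the logarithmic covolume, applied to $V$ and $V_k$, gives for some $j\ge1$
\[
\log\covol(x\cap V)\ge P(k-j)+P(k+j)-P(k)\ge P(k)+g_k .
\]
So $wV_k$ remains the subspace of least covolume.

(iii) By (ii), $V_k$ is transported by the flow for small $u$. Its squared covolume is proportional to $\pi_pe^{2u}+1-\pi_p$, which gives the derivative. The slopes are Lipschitz by the proof of (ii). Two Lipschitz functions have equal derivatives almost everywhere on the set where they agree. So for almost every $u$, if $k<i\le k'$ is the maximal run of slopes equal to $s_i$, then
\[
s_i'=\frac{\pi_p(V_{k'})-\pi_p(V_k)}{k'-k}\ge0.\qedhere
\]
\end{proof}

\end{document}
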